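\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\XX}{{\mathcal X}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\sHom}{{\mathcal H}om}
\newcommand{\sEnd}{{\mathcal E}nd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Regular bundles and the resolution property]
{Regular bundles and the resolution property for stacks with quasi-projective moduli space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
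We define regular bundles on an algebraic stack with finite stabilizers as the
vector bundles that locally absorb all others under tensor product. We classify
them over the strictly local rings of the coarse moduli space, and we glue these
local objects into a global regular bundle whenever the moduli space carries an
ample line bundle. It follows that every separated stack with finite stabilizers
and quasi-projective moduli space is a quotient stack, that it has the resolution
property, and that its torsion Brauer classes come from Azumaya algebras. The
stack may be singular, and its stabilizers may be wild or non-reduced. This
extends theorems of Gabber, Kresch--Vistoli and Bragg--Hall--Mathur.
\end{abstract}

\maketitle

\section*{Introduction}

A classical theorem of Serre says that every coherent sheaf on a quasi-projective
scheme is a quotient of a vector bundle. This fact, known as the \emph{resolution
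property}, is what allows one to study coherent sheaves and K-theory by means of
vector bundles. For algebraic stacks it has a geometric meaning. By work of Totaro
\cite{Totaro} and Gross \cite{Gross}, a Noetherian stack with affine stabilizers
has the resolution property precisely when it is the quotient of a quasi-affine
scheme by a general linear group. Now a separated stack $\XX$ with finite
stabilizers has a coarse moduli space $X$ \cite{KeelMori}, and so we are led to
the following question: if $X$ is quasi-projective, does Serre's theorem hold
on $\XX$?

The difficulty is that the bundles which come from $X$ do not see the stabilizers,
and there may be no other bundles in sight. Edidin, Hassett, Kresch and Vistoli
\cite{EHKV} showed that a $\mu_n$-gerbe is a quotient stack exactly when its Brauer
class is represented by an Azumaya algebra. For such gerbes over a quasi-projective
scheme the question is therefore answered by Gabber's theorem on the Brauer group
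\cite{Gabber,deJong}. Kresch and Vistoli \cite{KV} deduced from Gabber's theorem a
positive answer for \emph{smooth}, generically tame Deligne--Mumford stacks over a
field, and Bragg, Hall and Mathur \cite{BHM} removed the tameness assumption.
Mathur \cite{Mathur} proved the resolution property for normal tame stacks of
dimension two, with no projectivity assumption. For singular stacks in general the
question has, as far as we know, remained open, even for complex Deligne--Mumford
stacks with affine moduli space. In particular, the definition of a projective
stack in \cite{Kresch} has to require a quotient presentation in addition to a
projective moduli space.

In this paper we answer the question affirmatively. The only assumptions are that
$\XX$ is separated, of finite type over a Noetherian ring of finite dimension, with
finite stabilizers, and that $X$ is a scheme with an ample line bundle.

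The idea comes from the construction of the universal twist in equivariant K-theory
by B\'arcenas, Espinoza, Joachim and Uribe \cite{BEJU}, which builds on Atiyah and
Segal \cite{AtiyahSegal}. There one keeps only the \emph{stable} actions of the
isotropy groups, those in which every admissible irreducible representation occurs
infinitely often. Such local objects are rigid, and they can be glued. For a linear
representation on a non-zero separable Hilbert space $H$, stability amounts to
asking that $H\otimes V\cong H$ for every non-zero finite dimensional
representation $V$. In this form the condition has a counterpart in finite rank,
\[
E\otimes V\cong E^{\oplus \rk V},
\]
and this counterpart makes sense for coherent sheaves which are not locally free.
We impose it locally on $X$. In the topological setting the gluing rests on the
contractibility of unitary groups; here it will rest on the displayed identity
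itself.

The paper has four chapters. Chapter \ref{chapter absorbing} studies the situation
over a point of $X$. We show that the absorbing vector bundles over a strictly
local ring are classified by their rank, and that their fibers are multiples of the
regular representation of the stabilizer.

In Chapter \ref{chapter gluing} we define regular bundles and glue them. Over an
affine part of $X$ they are projective generators, and two of them which absorb
themselves globally have a common multiple. This produces a regular bundle around
any finite set of points contained in an affine open subset.

In Chapter \ref{chapter global} we assume that $X$ has an ample line bundle. We
extend the bundles of Chapter \ref{chapter gluing} to coherent sheaves, and cancel
their singularities against one another until none remain. The outcome is a regular
bundle on the whole of $\XX$; this is Theorem \ref{theorem main}, our main result.

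Chapter \ref{chapter consequences} draws the consequences: the resolution property,
quotient presentations, finite flat covers, embeddings into smooth stacks, and the
equality of the two Brauer groups of $\XX$. We end by saying what is left open.

\subsection{Notation} Throughout, $k$ is a Noetherian ring of finite Krull
dimension, and $\XX$ is an algebraic stack of finite type over $k$ with finite
diagonal; equivalently, $\XX$ is separated and its stabilizer group schemes are
finite. We denote by $\pi:\XX\to X$ the coarse moduli space, and we assume that $X$
is a scheme. For an $X$-scheme $U$ we put $\XX_U=\XX\times_XU$, and a sheaf
\emph{over} $U$ is a sheaf on $\XX_U$. For $x\in X$ we write $R_x$ for a strict
henselization of $\OO_{X,x}$, we write $\XX_x$ for $\XX_{\Spec R_x}$, and $F_x$ is
the pullback of a sheaf $F$ to $\XX_x$. The symbol $F^n$ always denotes a direct
sum; tensor powers are written $F^{\otimes n}$. A subset of $X$ has
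\emph{codimension at least $c$} if $\dim\OO_{X,x}\geq c$ at each of its points.

\subsection{Sources of the method} Besides \cite{BEJU}, we are indebted to the
proofs of Gabber's theorem. The plan of Chapter \ref{chapter gluing}, a finite flat
base change followed by a K-theoretic patching, is that of Gabber's affine case
\cite{Gabber}; see also \cite{Hoobler}. The device in Chapter \ref{chapter global}
of taking the kernel of a map from a sum of sheaves to their tensor product is due
to de Jong \cite{deJong}. Those arguments concern twisted sheaves, on which the
stabilizers act by scalars. Our contribution is to show that absorption makes them
work for arbitrary finite stabilizers which vary from point to point. Gabber's
theorem itself is not used. In topology, multiples of regular representations were
glued by L\"uck and Oliver \cite{LueckOliver} for proper actions of discrete
groups, and by Pardon \cite{Pardon} for orbispaces.

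\section{Properties of absorbing sheaves}\label{chapter absorbing}

\subsection{Charts} Let $U$ be an $X$-scheme. By a \emph{chart over $U$} we mean a
finite, locally free and surjective morphism $p:Z\to\XX_U$ from a scheme $Z$.
Charts can be pulled back along any morphism $U'\to U$. We quote the theorem of Keel
and Mori \cite{KeelMori} in the form in which it is proved in \cite{Conrad}.

\begin{theorem}\label{theorem KM}
The space $X$ is separated and of finite type over $k$, and $\pi$ is proper and
quasi-finite. For every flat morphism $U\to X$ the projection $\XX_U\to U$ is a
coarse moduli space, and in particular a homeomorphism on underlying spaces.
Moreover, there is an \'etale covering of $X$ over whose members charts exist.
\end{theorem}

Let $U$ be Noetherian and flat over $X$. If $Z\to\XX_U$ is a chart, then $Z\to U$
is proper and quasi-finite, hence finite. The direct image on $U$ of a coherent
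sheaf $M$ embeds into the direct image of $p^*M$, so it is coherent; by \'etale
descent this last conclusion holds even when there is no chart over $U$.
Consequently, for coherent sheaves $M$ and $N$ over $U$, the direct image of
$\sHom(M,N)$ is coherent. Its formation commutes with flat base change.

Note also that each $\XX_x$ is connected and has a chart $Z\to\XX_x$. The scheme
$Z$ is finite over $R_x$, so it is affine and semi-local.

\subsection{Detection of isomorphisms} We will repeatedly need to descend an
isomorphism from the rings $R_x$, and to cancel multiplicities. Both are handled by
the following form of the Noether--Deuring theorem.

\begin{lemma}\label{lemma ND}
Let $R$ be a Noetherian semi-local ring, flat over $X$, and let $M$ and $N$ be
coherent sheaves over $\Spec R$. Suppose that for every maximal ideal $\mathfrak m$
there is $n\geq1$ such that $M^n\cong N^n$ over a strict henselization of
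$R_{\mathfrak m}$. Then $M\cong N$.
\end{lemma}

\begin{proof}
The $R$-algebra $\Lambda=\End(M\oplus N)$ is finite. Let $e\in\Lambda$ be the
projection onto $M$, and consider the projective right modules $A=e\Lambda$ and
$B=(1-e)\Lambda$. Homomorphisms among $A$ and $B$ are the same as morphisms among
$M$ and $N$, so it is enough to prove that $A\cong B$.

Let $R'$ be the strict henselization of $R_{\mathfrak m}$ and $\kappa'$ its residue
field. By flat base change the hypothesis gives $A^n\otimes R'\cong B^n\otimes R'$
as $\Lambda\otimes R'$-modules. Hence $(A/\mathfrak mA)^n$ and $(B/\mathfrak mB)^n$
become isomorphic after the field extension $R/\mathfrak m\subset\kappa'$. They are
finite dimensional modules over the finite dimensional algebra
$\Lambda/\mathfrak m\Lambda$. The Noether--Deuring and Krull--Schmidt theorems
\cite[\S19]{Lam} therefore give $A/\mathfrak mA\cong B/\mathfrak mB$.

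If $J$ is the intersection of the maximal ideals of $R$, the Chinese remainder
theorem yields $A/JA\cong B/JB$. Since $J\Lambda$ lies in the radical of $\Lambda$,
and $A$ and $B$ are finitely generated and projective, we conclude that $A\cong B$.
\end{proof}

\begin{cor}\label{corollary spreading}
Let $U\subset X$ be an affine open subset, $T\subset U$ a finite set, and $M$, $N$
coherent sheaves over $U$ with $M_x\cong N_x$ for all $x\in T$. Then there is a
morphism $M\to N$, defined over $U$, which is an isomorphism over a principal open
neighborhood of $T$.
\end{cor}

\begin{proof}
Let $\Sigma$ be the multiplicative set of functions on $U$ which vanish at no point
of $T$. The ring $R=\Sigma^{-1}\OO(U)$ is semi-local and its maximal ideals belong
to $T$, so $M\cong N$ over $R$ by Lemma \ref{lemma ND}. Since $\Hom$ commutes with
localization, this isomorphism, multiplied by an element of $\Sigma$, comes from a
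morphism over $U$. The kernel and the cokernel of that morphism are coherent and
vanish over $R$. Their identity maps are thus killed by some $f\in\Sigma$, and they
vanish over $D(f)$.
\end{proof}

\subsection{Absorption and the regular representation}

\begin{definition}\label{definition absorbing}
A coherent sheaf $F$ on $\XX_x$ is \textbf{absorbing} if
\[
F\otimes V\cong F^{\rk V}
\]
for every vector bundle $V$ on $\XX_x$. A coherent sheaf $F$ defined over a
neighborhood of $x$ is \textbf{absorbing at $x$} if $F_x$ is absorbing.
\end{definition}

Direct sums of absorbing sheaves are absorbing, and so is the dual of an absorbing
vector bundle. The property on which Chapter \ref{chapter global} depends is equally
immediate: \emph{the tensor product of an absorbing sheaf with an arbitrary coherent
sheaf is absorbing}.

\begin{proposition}\label{proposition local}
Let $p:Z\to\XX_x$ be a chart of degree $d$ and put $P=p_*\OO_Z$. Then $P$ is
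absorbing, and every absorbing vector bundle $E$ of rank $r$ on $\XX_x$ satisfies
\begin{equation}\label{equation local}
E^d\cong P^r.
\end{equation}
Two absorbing vector bundles of the same rank on $\XX_x$ are isomorphic.
\end{proposition}

\begin{proof}
Let $V$ be a vector bundle of rank $v$ on $\XX_x$. As $Z$ is semi-local, the bundle
$p^*V$ is free, and the projection formula gives
\[
P\otimes V\cong p_*p^*V\cong P^v.
\]
If $E$ is absorbing as well, then $E^d\cong E\otimes P\cong P^r$. The last claim
follows from \eqref{equation local} and Lemma \ref{lemma ND} applied to $R=R_x$.
\end{proof}

Let us see what this says about the action of the stabilizers. For a finite group
scheme $\Gamma$ over a field we write $\OO(\Gamma)$ for its regular representation
and $|\Gamma|$ for the dimension of $\OO(\Gamma)$.

\begin{cor}\label{corollary fibers}
Let $E$ be an absorbing vector bundle of rank $r$ on $\XX_x$, and let
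$\xi:\Spec K\to\XX_x$ be a geometric point with stabilizer $\Gamma$. Then $|\Gamma|$
divides $r$, and the fiber of $E$ at $\xi$ is the representation
$\OO(\Gamma)^{r/|\Gamma|}$.
\end{cor}

\begin{proof}
Pull back the chart $p$ along the representable morphism $B\Gamma\to\XX_x$. We
obtain a finite locally free morphism $Z'\to B\Gamma$, where $Z'$ is an algebraic
space finite over $K$, that is, a finite $K$-scheme. The computation in Proposition
\ref{proposition local} applies to this morphism, and also to $\Spec K\to B\Gamma$,
whose direct image is $\OO(\Gamma)$. Therefore
\[
(P_\xi)^{|\Gamma|}\cong P_\xi\otimes\OO(\Gamma)\cong\OO(\Gamma)^d,
\]
and \eqref{equation local} gives $(E_\xi)^{d|\Gamma|}\cong\OO(\Gamma)^{dr}$. The
invariants of $\OO(\Gamma)$ have dimension one, so those of $E_\xi$ have dimension
$r/|\Gamma|$, which is thus an integer. The Krull--Schmidt theorem finishes the
proof.
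\end{proof}

\section{Regular bundles and their gluing}\label{chapter gluing}

We now pass from the rings $R_x$ to open subsets of $X$. After defining the global
objects, we show how two of them can be glued, and then we construct them around
finite sets of points.

\subsection{Regular bundles}

\begin{definition}\label{definition regular}
Let $U\subset X$ be open. A \textbf{regular bundle} over $U$ is a vector bundle on
$\XX_U$ which has positive rank everywhere and is absorbing at every point of $U$.
\end{definition}

Direct sums and tensor products of regular bundles are regular, and so are their
twists by line bundles from $U$. The first examples come from charts: if
$p:Z\to\XX_U$ is a chart, then $p_*\OO_Z$ is a regular bundle over $U$ by
Proposition \ref{proposition local}.

The functor $\pi_*$ is not exact when the stabilizers are wild. Regular bundles
repair this defect.

\begin{proposition}\label{proposition projective}
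Let $E$ be a regular bundle over $U$. The functor $M\mapsto\pi_*\sHom(E,M)$ on
quasi-coherent sheaves over $U$ is exact, and it sends non-zero sheaves to non-zero
sheaves. If $U$ is affine, then $E$ is a projective object among the quasi-coherent
sheaves over $U$, and every coherent sheaf over $U$ is a quotient of some $E^n$.
\end{proposition}

\begin{proof}
By flat base change the first assertion can be checked over the rings $R_x$. The
bundle $E_x^\vee$ is absorbing, so $(E_x^\vee)^d\cong P^r$ in the notation of
Proposition \ref{proposition local}. This gives a natural isomorphism
\[
\Hom(E_x,M)^d\cong H^0(\XX_x,P\otimes M)^r=H^0(Z,p^*M)^r.
\]
The right hand side is exact and faithful in $M$, because $p$ is faithfully flat
and $Z$ is affine.

If $U$ is affine, it follows that $\Hom(E,-)$ is exact and detects non-zero sheaves.
For $M$ coherent, finitely many generators of the $\OO(U)$-module $\Hom(E,M)$ define
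a morphism $E^n\to M$. Its cokernel is killed by $\Hom(E,-)$, and hence is zero.
\end{proof}

\subsection{Gluing of local objects} Two regular bundles of the same rank are
locally isomorphic, but there is no reason for them to agree on the intersection of
two open sets. The remedy is to ask for one instance of absorption to hold globally.
If $E$ has rank $r$ and $E\otimes E\cong E^r$, then $[E]/r$ is an idempotent in
rational K-theory, and two idempotents whose difference is nilpotent are equal. The
next proof carries out this remark at the level of bundles.

\begin{proposition}\label{proposition gluing}
Let $W\subset X$ be an affine open subset. Let $E$ and $F$ be regular bundles over
$W$, both of constant rank $r$, such that
\[
E\otimes E\cong E^r\qquad\text{and}\qquad F\otimes F\cong F^r.
\]
Then $E^N\cong F^N$ for some $N\geq1$.
\end{proposition}

\begin{proof}
By Proposition \ref{proposition local} we have $E_x\cong F_x$ for all $x\in W$.
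Corollary \ref{corollary spreading} and quasi-compactness provide morphisms
$\varphi_1,\dots,\varphi_m:E\to F$ over $W$ and an open covering $W_1,\dots,W_m$ of
$W$, such that $\varphi_i$ is an isomorphism over $W_i$. Repeating one of them if
necessary, we may take $m$ odd.

Regard each $\varphi_i$ as a complex in degrees $0$ and $1$, and let $C^\bullet$ be
the tensor product of these $m$ complexes. Over $W_i$ one of the factors is
contractible, so $C^\bullet$ is acyclic. Its term of degree $j$ is
\[
\bigl(E^{\otimes(m-j)}\otimes F^{\otimes j}\bigr)^{\binom mj},
\]
which is regular, and hence projective by Proposition \ref{proposition projective}.
A bounded acyclic complex of projective objects splits. Thus the sum of the even
terms is isomorphic to the sum of the odd terms.

Put $s=r^{m-1}$. By hypothesis the term of degree $0$ is isomorphic to $A:=E^s$, and
the term of degree $m$ to $A':=F^s$. For $0<j<m$ the term of degree $j$ is a sum of
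$\binom mj r^{m-2}$ copies of $E\otimes F$, so it is isomorphic to the term of degree
$m-j$. Since $j$ and $m-j$ have opposite parity, we obtain
\[
A\oplus B\cong A'\oplus B,
\]
where $B$ is a sum of copies of $E\otimes F$.

By Proposition \ref{proposition projective} the bundle $B$ is projective and, for
large $t$, it is a quotient of both $A^t$ and $(A')^t$. It is therefore a direct
summand of both. Adding complements we get
\[
A\oplus A^t\cong A'\oplus A^t\qquad\text{and}\qquad
A\oplus(A')^t\cong A'\oplus(A')^t.
\]
Applying each of these isomorphisms $t$ times, we find
\[
A^{2t}\cong(A')^t\oplus A^t\cong(A')^{2t},
\]
and we may take $N=2st$.
\end{proof}

\begin{lemma}\label{lemma Zariski}
Suppose that $X$ is affine and is covered by open subsets over which regular bundles
exist. Then every finite set $T\subset X$ has an open neighborhood over which there
is a regular bundle of constant rank.
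\end{lemma}

\begin{proof}
We argue by induction on the number of points, the case of one point being clear.
Write $T=T'\cup\{x\}$. Let $E$ and $F$ be regular bundles of constant rank over
neighborhoods $U$ of $T'$ and $V$ of $x$ respectively. After passing to multiples
they have the same rank $r$. By prime avoidance we may shrink $U$ and $V$ so that
they are affine.

At each point of $T'$ we have $E\otimes E\cong E^r$ over the strict henselization,
because $E$ is absorbing. By Corollary \ref{corollary spreading} we may shrink $U$
further, keeping it affine, so that $E\otimes E\cong E^r$ over $U$. In the same way
we arrange that $F\otimes F\cong F^r$ over $V$. The intersection $U\cap V$ is affine,
so Proposition \ref{proposition gluing} gives an isomorphism $E^N\cong F^N$ over it.
Gluing along this isomorphism we obtain a regular bundle of rank $Nr$ over $U\cup V$.
\end{proof}

\subsection{Regular bundles around a finite set} Theorem \ref{theorem KM} only gives
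charts in the \'etale topology. Following Gabber, we pass to a finite flat cover of
$X$ on which they exist in the Zariski topology, and then take a direct image.

\begin{proposition}\label{proposition finite sets}
Let $T$ be a finite subset of an affine open subset of $X$. Then there is a regular
bundle of constant rank over some open neighborhood of $T$.
\end{proposition}

\begin{proof}
We may assume that $X=\Spec R$. By Theorem \ref{theorem KM} and the local structure
of \'etale morphisms \cite[Tag 00UE]{Stacks}, there are finitely many algebras
\[
R_i=\bigl(R[t]/(f_i)\bigr)[1/g_i],\qquad f_i,g_i\in R[t],\quad f_i\ \text{monic},
\]
whose spectra cover $X$ and over each of which there is a chart. Adjoining roots one
at a time, we find a finite free $R$-algebra $S$ of positive rank over which every
$f_i$ is a product of linear factors.

Let $\mathfrak q$ be a prime of $S$. For some $i$ the ring
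$R_i\otimes_R\kappa(\mathfrak q)$ is non-zero. Hence $f_i$ has a root $a\in S$ with
$g_i(a)\notin\mathfrak q$, and $t\mapsto a$ defines a homomorphism of $R$-algebras
$R_i\to S[1/g_i(a)]$. This shows that charts, and with them regular bundles, exist
Zariski locally on $Y=\Spec S$.

The stack $\XX_Y$ satisfies our standing assumptions and has moduli space $Y$. Let
$q$ denote both $Y\to X$ and $\XX_Y\to\XX$. Lemma \ref{lemma Zariski} gives a regular
bundle $E$ of constant rank over a neighborhood of the finite set $q^{-1}(T)$. Since
$q$ is closed, we may take this neighborhood to be $q^{-1}(U)$ for an open
neighborhood $U$ of $T$. Then $q_*E$ is a vector bundle of constant positive rank
over $U$.

It remains to check absorption at a point $x\in U$. The ring $S\otimes_RR_x$ is a
finite product of local rings. Each factor is ind-\'etale over $S$ and henselian with
separably closed residue field, so it is a strict henselization of $Y$ at a point
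above $x$. If $V$ is a vector bundle of rank $v$ on $\XX_x$, we therefore have
$E\otimes q^*V\cong E^v$ over every factor, and
\[
(q_*E)_x\otimes V\cong q_*(E\otimes q^*V)\cong(q_*E)_x^{\,v}.\qedhere
\]
\end{proof}

\section{A regular bundle for stacks with quasi-projective moduli space}
\label{chapter global}

Throughout this chapter $X$ carries an ample line bundle $L$, and we also write $L$
for its pullback to $\XX$. Every finite subset of $X$ is then contained in an affine
open subset of the form $X_\sigma$, where $\sigma$ is a section of a positive power
of $L$ \cite[II, 4.5.4]{EGA}.

\subsection{Morphisms which are invertible at given points} Ampleness gives the
following global version of Corollary \ref{corollary spreading}.

\begin{lemma}\label{lemma ample}
Let $M$ and $N$ be coherent sheaves on $\XX$, and let $T\subset X$ be a finite set
such that $M_x\cong N_x$ for all $x\in T$. Then there are an integer $n$ and a
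morphism $M\otimes L^{\otimes(-n)}\to N$ on $\XX$ which is an isomorphism over an open
neighborhood of $T$.
\end{lemma}

\begin{proof}
Choose $\sigma\in H^0(X,L^{\otimes a})$ with $X_\sigma$ affine and $T\subset X_\sigma$,
and put $\HH=\pi_*\sHom(M,N)$. Corollary \ref{corollary spreading} gives a section
$\varphi\in H^0(X_\sigma,\HH)$ which is an isomorphism near $T$. For large $b$ the
section $\sigma^b\varphi$ extends to an element of
\[
H^0(X,\HH\otimes L^{\otimes ab})=\Hom(M\otimes L^{\otimes(-ab)},N),
\]
by \cite[I, 9.3.1]{EGA}, and this is the required morphism.
\end{proof}

\subsection{Cancellation of singularities} For an integer $c\geq0$ let us consider
the following statement.

\begin{itemize}
\item[$(A_c)$] For every finite set $T\subset X$ there are a coherent sheaf $F$ on
$\XX$ and an open set $U\supset T$, such that $F$ is a regular bundle of constant rank
over $U$, and $X\setminus U$ has codimension at least $c$.
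\end{itemize}

A coherent sheaf on an open substack of $\XX$ extends to a coherent sheaf on $\XX$
\cite[Cor.~15.5]{LMB}. Hence $(A_0)$ follows from Proposition
\ref{proposition finite sets}. To increase $c$ we will use an elementary remark:
\begin{itemize}
\item[$(*)$] If a locally closed subset of $X$ has codimension at least $c$, then it
has finitely many generic points, and its remaining points form a set of codimension
at least $c+1$.
\end{itemize}

\begin{proposition}\label{proposition induction}
The statement $(A_c)$ implies $(A_{c+1})$.
\end{proposition}

\begin{proof}
Fix a finite set $T$ and put $m=c+2$.

\smallskip
\emph{Sheaves in general position.} Using $(A_c)$, choose pairs $(F_j,U_j)$ for
$j=1,\dots,2m$ one after the other, in such a way that $U_j$ contains $T$ and the
generic points of $X\setminus U_l$ for all $l<j$. Passing to multiples, we may assume
that the rank of $F_j$ over $U_j$ is the same number $\rho$ for all $j$. Let $B$ be the
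closed set of points which lie outside at least two of the $U_j$. By $(*)$ it has
codimension at least $c+1$.

\smallskip
\emph{Making the singularities absorbing.} For $i=1,\dots,m$ define
\[
H_i=F_{2i-1}\otimes F_{2i},\qquad V_i=U_{2i-1}\cap U_{2i}.
\]
The sheaf $H_i$ is a regular bundle of rank $r=\rho^2$ over $V_i$. At a point outside
$B$ at least one of its two factors is absorbing. So $H_i$ is absorbing at \emph{every}
point outside $B$, including those where it is not locally free. Put
\[
H=H_1\otimes\dots\otimes H_m,\qquad V=\bigcap_iV_i,\qquad
O_i=\Bigl(\bigcap_{j\neq i}V_j\Bigr)\setminus B.
\]
The open sets $O_i$ cover $X\setminus B$, and $T\subset V\subset O_i$ for all $i$. At a
point $x\in O_i$ the sheaf $H_i$ is absorbing, and the product of the remaining factors
of $H$ is a vector bundle of rank $s=r^{m-1}$. Therefore
\begin{equation}\label{equation absorb}
H_x\cong(H_i^s)_x\qquad\text{for all }x\in O_i.
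\end{equation}

\smallskip
\emph{The morphisms.} We construct, successively for $i=1,\dots,m$, an open set
$W_i\subset O_i$ and a morphism
\[
\psi_i:M_i:=H_i^s\otimes L^{\otimes(-n_i)}\longrightarrow H
\]
on $\XX$ which is an isomorphism over $W_i$. Let $T_i$ be the finite set consisting of
the points of $T$, the generic points of $O_i\setminus V$, and the generic points of
$V\setminus(W_1\cup\dots\cup W_{i-1})$. It is contained in $O_i$. By
\eqref{equation absorb} and Lemma \ref{lemma ample} we can choose $n_i$, $\psi_i$ and
$W_i$ so that $T_i\subset W_i\subset O_i$.

\smallskip
\emph{The kernel.} Define
\[
F=\ker\Bigl((\psi_1,\dots,\psi_m):M_1\oplus\dots\oplus M_m\longrightarrow H\Bigr),
\qquad U=W_1\cup\dots\cup W_m.
\]
Over $W_i$ the morphism $\psi_i$ is invertible, so the projection
\[
F\longrightarrow\bigoplus_{j\neq i}M_j
\]
is an isomorphism there. Since $W_i\subset V_j$ for $j\neq i$, the target is a regular
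bundle of rank $(m-1)sr$ over $W_i$. Hence $F$ is a regular bundle of constant rank
over $U$, and $U$ contains $T$.

\smallskip
\emph{The codimension.} Let $x\notin U$. We must show that $\dim\OO_{X,x}\geq c+1$, and
there are three cases.
\begin{itemize}
\item If $x\in B$, this has already been observed.
\item If $x\notin B$ and $x\notin V$, then $x\in O_i\setminus V$ for some $i$. This set
is contained in $X\setminus V_i$, so it has codimension at least $c$. Its generic points
lie in $W_i$, so $x$ is not one of them, and $(*)$ applies.
\item If $x\in V$, we use that $W_i$ contains the generic points of
$V\setminus(W_1\cup\dots\cup W_{i-1})$. By $(*)$ and induction on $i$, the set
$V\setminus(W_1\cup\dots\cup W_i)$ has codimension at least $i$. Taking $i=m$ we get
$\dim\OO_{X,x}\geq c+2$.
\end{itemize}
The pair $(F,U)$ therefore has the properties required in $(A_{c+1})$.
\end{proof}

Putting the three chapters together, we arrive at the main result.

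\begin{theorem}\label{theorem main}
Let $k$ be a Noetherian ring of finite Krull dimension, and let $\XX$ be an algebraic
stack of finite type over $k$ with finite diagonal. Suppose that the coarse moduli space
$X$ is a scheme with an ample line bundle. Then $\XX$ carries a regular bundle $E$ of
constant rank. At every geometric point, the fiber of $E$ is a non-zero multiple of the
regular representation of the stabilizer.
\end{theorem}

\begin{proof}
The statement $(A_0)$ holds, so $(A_c)$ holds for all $c$ by Proposition
\ref{proposition induction}. The scheme $X$ has finite dimension, and for $c>\dim X$ a
subset of codimension at least $c$ is empty. This gives $E$. Every geometric point of
$\XX$ lifts to some $\XX_x$, so the description of the fibers follows from Corollary
\ref{corollary fibers}.
\end{proof}

\section{Resolution property, quotient presentations and Azumaya algebras}
\label{chapter consequences}

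In this chapter $\XX$ satisfies the hypotheses of Theorem \ref{theorem main}, $L$ is an
ample line bundle on $X$, and $E$ is a regular bundle of constant rank on $\XX$.

\subsection{The resolution property} We can now answer the question raised in the
introduction.

\begin{theorem}\label{theorem resolution}
Every coherent sheaf on $\XX$ is a quotient of a vector bundle of the form
$(E\otimes L^{\otimes(-n)})^N$. Moreover $\XX\cong[Y/GL_r]$ for some quasi-affine scheme
$Y$ and some $r$.
\end{theorem}

\begin{proof}
Let $M$ be coherent and put $\HH=\pi_*\sHom(E,M)$. By Proposition
\ref{proposition projective} the evaluation morphism
\begin{equation}\label{equation evaluation}
\pi^*\HH\otimes E\longrightarrow M
\end{equation}
is surjective over every affine open subset of $X$, and hence surjective. The sheaf $\HH$
is coherent and $L$ is ample, so $\HH$ is a quotient of some $(L^{\otimes(-n)})^N$. This
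proves the first assertion.

By \cite[Theorem 1.1]{Gross}, a quasi-compact and quasi-separated stack with affine
stabilizers has the resolution property if and only if it is the quotient of a
quasi-affine scheme by a general linear group. This gives the second assertion.
\end{proof}

The surjectivity of \eqref{equation evaluation} extends to quasi-coherent sheaves, as
these are unions of coherent subsheaves. When $\XX$ is a tame Deligne--Mumford stack, it
says that $E$ is a \emph{generating sheaf} in the sense of Olsson and Starr
\cite{OlssonStarr}. Thus generating sheaves always exist when the moduli space is
quasi-projective.

\subsection{Deligne--Mumford stacks over a field} Two known structure theorems have a
quotient presentation among their hypotheses. That hypothesis can now be dropped.

\begin{cor}
Let $\XX$ be a separated Deligne--Mumford stack of finite type over a field, with
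quasi-projective coarse moduli space.
\begin{enumerate}
\item There is a finite, flat and surjective morphism from a quasi-projective scheme
to $\XX$.
\item If the field has characteristic zero, then $\XX$ admits a locally closed embedding
into a smooth proper Deligne--Mumford stack with projective coarse moduli space.
\end{enumerate}
\end{cor}

\begin{proof}
Under the additional assumption that $\XX$ is a quotient stack, (1) is
\cite[Theorem 2.1]{KV} and (2) is \cite[Theorem 5.3]{Kresch}. That assumption holds by
Theorem \ref{theorem resolution}.
\end{proof}

In particular, in characteristic zero a proper Deligne--Mumford stack is projective in
the sense of \cite{Kresch} if and only if its coarse moduli space is projective.

\subsection{The Brauer group} In \cite{BEJU} every equivariant class of degree three is
realized by a stable bundle of projective Hilbert spaces. The algebraic counterpart is
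the following extension of Gabber's theorem from schemes to stacks. Cohomology is taken
in the fppf topology.

\begin{theorem}\label{theorem Brauer}
Every torsion class in $H^2(\XX,\Gm)$ is the class of an Azumaya algebra on $\XX$.
\end{theorem}

\begin{proof}
Let $\alpha$ be a class with $n\alpha=0$. By the Kummer sequence it comes from a
$\mu_n$-gerbe $\GG\to\XX$. The stack $\GG$ is of finite type over $k$, its diagonal is
finite, and its coarse moduli space is again $X$. By Theorem \ref{theorem main} it
carries a regular bundle $E'$. The action of $\mu_n$ splits $E'$ into weight spaces, and
we denote by $E'_1$ the summand of weight one, which is a vector bundle.

Let $\Gamma\supset\mu_n$ be the stabilizer of a geometric point of $\GG$. The fiber of
$E'$ is a non-zero multiple of $\OO(\Gamma)$, and $\OO(\Gamma)$ surjects onto
$\OO(\mu_n)$, in which every weight occurs. So $E'_1$ has positive rank everywhere. The
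algebra $\sEnd(E'_1)$ has weight zero, and therefore descends to an Azumaya algebra on
$\XX$. The pullback of this algebra to $\GG$ is split by a bundle of weight one, so its
class is $\alpha$ or $-\alpha$, according to the sign convention. In the second case we
take the opposite algebra.
\end{proof}

\subsection{The role of the hypotheses} Separatedness and finiteness of the stabilizers
cannot simply be omitted. In \cite{EHKV} one finds a non-separated Deligne--Mumford stack,
and a $\Gm$-gerbe over a normal surface, which are not quotient stacks.

The ample line bundle was not used in Chapters \ref{chapter absorbing} and
\ref{chapter gluing}. Hence, by Propositions \ref{proposition projective} and
\ref{proposition finite sets}, the resolution property holds Zariski locally on $X$ as
soon as $X$ is a scheme. We have not decided whether a regular bundle exists globally
when $X$ is separated but has no ample line bundle. By the proof of Theorem
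\ref{theorem Brauer}, a positive answer would also settle Grothendieck's question on the
Brauer group for all separated schemes of finite type over $k$.

\end{document}
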